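\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\G}{\mathsf G}\newcommand{\Hh}{\mathsf H}\newcommand{\K}{\mathsf K}
\newcommand{\Ll}{\mathsf L}\newcommand{\F}{\mathsf F}\newcommand{\I}{\mathsf I}
\newcommand{\ggo}{\mathfrak g}\newcommand{\hgo}{\hat{\mathfrak g}}
\newcommand{\hg}{\mathfrak h}\newcommand{\kg}{\mathfrak k}\newcommand{\lgo}{\mathfrak l}
\newcommand{\qg}{\mathfrak q}\newcommand{\rg}{\mathfrak r}\newcommand{\ngo}{\mathfrak n}
\newcommand{\fg}{\mathfrak f}\newcommand{\ig}{\mathfrak i}\newcommand{\mg}{\mathfrak m}
\newcommand{\sg}{\mathfrak s}\newcommand{\cg}{\mathfrak c}\newcommand{\bg}{\mathfrak b}
\newcommand{\ug}{\mathfrak u}\newcommand{\jg}{\mathfrak j}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\ric}{ric}\DeclareMathOperator{\Rm}{Rm}
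\DeclareMathOperator{\scal}{scal}\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Immortal homogeneous Ricci flows are covered by Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Alekseevskii conjecture: a homogeneous Ricci flow is
immortal if and only if its universal cover is diffeomorphic to $\RR^n$. We also
show that a homogeneous space with Ricci curvature close to $-1$ is a
simply-connected solvmanifold. Both proofs rest on the survival of the Levi
factor of the isometry group in a suitable limit soliton.
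\end{abstract}

\maketitle

A solution $(M^n,g(t))$ of the Ricci flow $\partial_t g=-2\ric_g$ is
\emph{homogeneous} if every $g(t)$ is homogeneous. It is \emph{immortal} if it
exists for all $t\geq0$, and otherwise it has \emph{finite extinction time}. The
simplest non-flat immortal solutions start at Einstein metrics of negative scalar
curvature. B\"ohm and Lafuente showed that such a metric on $\RR^n$, if
homogeneous, is isometric to a solvmanifold \cite{BL22}. They then proved the
Alekseevskii conjecture, which says that no underlying manifold other than
$\RR^n$ occurs \cite{BL23}. These results were extended to Einstein manifolds
with cocompact symmetry in \cite{BLuni} and, by Martinez Wagner, in \cite{MW}.

Homogeneous Ricci flows on spaces covered by $\RR^n$ are immortal by \cite{BB},
\cite{Laf}. The converse was posed as a problem in \cite{BL18} and has become
known as the \emph{dynamical Alekseevskii conjecture}. Our main result
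confirms it.

\begin{teointro}\label{thm_main}
A homogeneous Ricci flow is immortal if and only if the universal cover of the
underlying manifold is diffeomorphic to $\RR^n$.
\end{teointro}

Theorem \ref{thm_main} was proved by B\"ohm for compact spaces \cite{Boh}. Araujo
proved it for isometry groups with a compact semisimple normal subgroup
\cite{Ara1}, for awesome metrics on semisimple spaces \cite{Ara2}, and for a
further family \cite{Ara3}. Billon settled dimension five \cite{Bil}. To our
knowledge, the case of arbitrary left-invariant metrics on $\mathsf{SL}(3,\RR)$
was open.

There are two difficulties. Non-contractible spaces such as $\mathsf{SL}(3,\RR)$
may carry homogeneous metrics of negative Ricci curvature \cite{DL}, so no
direction has to shrink initially. Moreover, although blow-down limits are
contractible by \cite{BL18}, \cite{BL23}, topology can disappear in a pointed
limit, as it does for round spheres of growing radius.

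The universal cover of a closed locally homogeneous manifold is homogeneous
\cite{Sin}, and a contractible homogeneous space is diffeomorphic to $\RR^n$.
Hence we obtain

\begin{corintro}
The Ricci flow of a closed locally homogeneous manifold is immortal if and only
if the manifold is aspherical.
\end{corintro}

Our second result replaces the Einstein equation in the main theorems of
\cite{BL22} and \cite{BL23} by an open condition.

\begin{teointro}\label{thm_pinch}
For each $n$ there is $\varepsilon(n)>0$ such that every homogeneous manifold
$(M^n,g)$ with
\[
 -(1+\varepsilon(n))\,g\;\leq\;\ric_g\;\leq\;-(1-\varepsilon(n))\,g
\]
is isometric to a simply-connected solvable Lie group with a left-invariant
metric.
\end{teointro}

Our proof gives no explicit value of $\varepsilon(n)$. The dependence on $n$
cannot be removed: we show in Appendix \ref{app} that necessarily
$\varepsilon(n)=O(n^{-1/2})$.

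For semisimple groups we also determine the long-time limit. For awesome metrics
this was done in \cite{Ara2}.

\begin{teointro}\label{thm_ss}
Let $(M^n,g(t))$ be a simply-connected immortal homogeneous Ricci flow with a
transitive semisimple group $\G$ of isometries. Then $(M,g(t)/t)$ converges as
$t\to\infty$, in the pointed Cheeger--Gromov topology, to $X\times\RR^k$. Here
$X$ is the symmetric space of non-compact type with isometry algebra
$\operatorname{Lie}(\G)$ and Einstein constant $-\frac12$.
\end{teointro}

For real-type solvable groups, uniqueness of the limit was studied in
\cite{BL19}. We do not settle it for general $\G$. Note also that all our proofs
use the Alekseevskii conjecture, so they do not reprove it.

Let us outline the proof of Theorem \ref{thm_main}. We measure Killing fields by
their $1$-jet at a point, using the metric $g(t)/t$. This gives the Levi factor
$\lgo$ of the isometry algebra a volume $v(t)$. Since the curvature of $g(t)/t$
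is bounded and the Killing form of $\lgo$ is non-degenerate, $v$ is bounded away
from zero. We blow down at times after which $v$ never drops by more than half.
The limit is a solvsoliton. The structure theory of Lafuente and Lauret
\cite{LL} implies that on a solvsoliton the corresponding volume tends to zero,
unless the limit of $\lgo$ is still semisimple. So $\lgo$ survives. Its compact
semisimple subalgebras have fixed points in the limit, and we show that they had
fixed points all along. The use of limits of Killing fields, which may fail to be
transitive, goes back to \cite{Heb} and \cite{BL18}.

Section \ref{sec_lim} treats limits of Killing fields, and Section \ref{sec_sol}
contains the volume decay on solvsolitons. Theorems \ref{thm_main},
\ref{thm_pinch} and \ref{thm_ss} are proved in Sections \ref{sec_main},
\ref{sec_pinch} and \ref{sec_ss}, respectively.

\section{Limits of Killing fields}\label{sec_lim}

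All manifolds are connected. We regard the Lie algebra of a group of isometries
of $(M^n,g)$ as an algebra of Killing fields. For a space $V$ of Killing fields
and $o\in M$ we set
\[
 V\cdot o:=\{X_o:X\in V\},\qquad V^o:=\{X\in V:X_o=0\}.
\]
A subalgebra $\ggo$ is \emph{transitive} if $\ggo\cdot o=T_oM$. In that case, for
$Z\in\ggo^o$ the map $\ad Z$ induces the skew-symmetric endomorphism
$-(\nabla Z)_o$ on $\ggo/\ggo^o\simeq T_oM$. If this endomorphism is nilpotent,
then $Z=0$. In particular, nilpotent ideals of $\ggo$ meet $\ggo^o$ trivially.

We give the space of Killing fields the scalar product with norm
\begin{equation}\label{eq_norm}
 \Vert X\Vert^2:=|X_o|^2+|(\nabla X)_o|^2 .
\end{equation}
Recall that $[X,Y]=\nabla_XY-\nabla_YX$ and $\nabla_Y(\nabla X)=\pm\Rm(Y,X)$.
Hence
\begin{equation}\label{eq_bracket}
 \Vert[X,Y]\Vert\leq C\,\Vert X\Vert\,\Vert Y\Vert ,
\end{equation}
where $C$ depends only on $n$ and a bound for $|\Rm|$.

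Let now $(M_i^n,g_i,o_i)$ be a sequence of pointed simply-connected manifolds,
and let $\G_i$ be connected transitive Lie groups of isometries, with Lie
algebras $\ggo_i$ and isotropy algebras $\hg_i:=\ggo_i^{o_i}$. Assume that each
derivative $\nabla^k\Rm$ is bounded independently of $i$. We pass to subsequences
without comment. In particular, all dimensions below are independent of $i$.

Identify $T_{o_i}M_i$ isometrically with $\RR^n$, and pull back $g_i$ by the
exponential map to a ball $B\subset\RR^n$ of small fixed radius $10r$. These
metrics converge smoothly. Suppose that $\psi\in\G_i$ and $\psi(o_i)=\exp(x)$
with $|x|\leq r$. Then there is a unique isometric embedding $\tilde\psi$ of the
ball of radius $5r$ into $B$ with $\tilde\psi(0)=x$ and
$\exp\circ\,\tilde\psi=\psi\circ\exp$. We call it a \emph{lift} of $\psi$.
Sequences of lifts subconverge smoothly, so the limit metric is locally
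homogeneous near $0$.

We say that the $M_i$ \emph{converge locally} to a simply-connected homogeneous
space $(S,g,o)$ if, after shrinking $B$, the limit is isometric to a ball around
$o$. We assume this from now on and view $B$ as a subset of $S$. Let $\I$ be the
isometry group of $S$ and $\ig$ its Lie algebra. Since $S$ is analytic, complete
and simply-connected, its local isometries and local Killing fields extend
globally \cite{Nom}.

Killing fields $X_i\in\ggo_i$ with $\Vert X_i\Vert$ bounded subconverge smoothly
on $B$, and so define an element of $\ig$. Using orthonormal bases, subspaces
$V_i\subset\ggo_i$ therefore converge to a subspace $V_\infty\subset\ig$ of the
same dimension. Brackets converge as well. The subalgebra $\ggo_\infty$ need not
be transitive, but it is an ideal in a transitive one.

\begin{lemma}\label{lem_hat}
There is a transitive subalgebra $\hgo$ with
$\ggo_\infty\subset\hgo\subset\ig$ such that, for all small $X\in\hgo$, the
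isometry $\exp X$ is a limit of lifts of elements of $\G_i$. In particular,
limits of $\G_i$-invariant tensor fields and limits of ideals of $\ggo_i$ are
$\hgo$-invariant.
\end{lemma}

\begin{proof}
We may assume that the sets of $1$-jets at $0$ of all lifts converge in the
Hausdorff sense. The limit is a compact symmetric subset $P\subset\I$. It
contains $\psi_1\psi_2$ whenever $\psi_1,\psi_2\in P$ and
$d(o,\psi_1\psi_2o)<r$. By Cartan's theorem on closed local subgroups, $P$
agrees near the identity with $\exp U$, where $U$ is a small neighbourhood of $0$
in a subalgebra $\hgo$. Local flows of fields in $\ggo_i$ are lifts, so
$\ggo_\infty\subset\hgo$. The compact set
$\{\psi\in P:d(o,\psi o)\leq r/2\}$ is covered by finitely many translates of
$\exp U$, and it moves $o$ onto a whole ball. Thus $\hgo$ is transitive.
\end{proof}

The isotropy algebra $\ggo_\infty^o$ may be larger than $\hg_\infty$. The next
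lemma shows that semisimple subalgebras do not see the difference.

\begin{lemma}\label{lem_iso}
Every subalgebra $\kg\subset\ggo_\infty^o$ with $[\kg,\kg]=\kg$ is contained in
$\hg_\infty$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $e^i_1,\dots,e^i_N$ of $\ggo_i$ whose values at $o_i$
are pairwise orthogonal, of lengths $\sigma^i_1\leq\dots\leq\sigma^i_N$. We may
assume that $e_a^i\to e_a$. Let $V_j$ be the span of $e_1,\dots,e_j$. Then
$\hg_\infty=V_d$ and $\ggo_\infty^o=V_m$ for some $d\leq m$. For $d<a\leq m$ the
unit vectors $u_a^i:=(e_a^i)_{o_i}/\sigma_a^i$ converge to vectors
$u_a\perp\ggo_\infty\cdot o$.

If $Z\in\ggo_\infty^o$ and $Y\in\hgo$, then
$(\nabla_YZ)_o=[Y,Z]_o\in\ggo_\infty\cdot o$. Since $\hgo$ is transitive, the
skew-symmetric map $(\nabla Z)_o$ has image in $\ggo_\infty\cdot o$. Hence it
annihilates all $u_a$.

Fix $j$ with $d<j\leq m$ and let $a,b\leq j$. Setting $u_a^i:=0$ for $a\leq d$,
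we get
\[
 [e_a^i,e_b^i]_{o_i}
 =\sigma_a^i\,\nabla_{u_a^i}e_b^i-\sigma_b^i\,\nabla_{u_b^i}e_a^i ,
\]
and this vector, divided by $\sigma_j^i$, tends to zero. If
$[e_a^i,e_b^i]=\sum_kc^i_ke_k^i$, its squared length is
$\sum_k(c_k^i\sigma_k^i)^2$. So $c_k^i\to0$ for all $k\geq j$, that is,
$[V_j,V_j]\subset V_{j-1}$. By descending induction, $\kg\subset V_d$.
\end{proof}

We will also use the stability of semisimple subalgebras.

\begin{theorem}[\cite{PR}, \cite{Ric}]\label{thm_stab}
Let $\mu_i\to\mu$ be Lie brackets on $\RR^N$, and let
$\iota:\lgo\to(\RR^N,\mu)$ be an injective homomorphism with $\lgo$ semisimple.
Then for large $i$ there are homomorphisms $\iota_i:\lgo\to(\RR^N,\mu_i)$ with
$\iota_i\to\iota$.
\end{theorem}

Set $\qg_i:=[\ggo_i,\ggo_i]$ and let $\rg_i$ be the radical of $\qg_i$. It is a
nilpotent ideal of $\ggo_i$, and $\qg_i/\rg_i$ is isomorphic to a Levi factor of
$\ggo_i$. The following definition records what remains of this in the limit. We
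write $\rho$ for the spectral radius.

For subspaces $\rg\subset\qg\subset\ig$, let $\F(\qg,\rg)$ be the closed subgroup
of those $\psi\in\I$ which preserve $\qg$ and $\rg$ and have determinant $\pm1$
on $\qg/\rg$. Its Lie algebra is
\[
 \fg(\qg,\rg)=\{X\in\ig:\ [X,\qg]\subset\qg,\ [X,\rg]\subset\rg,\
 \tr(\ad X|_{\qg/\rg})=0\}.
\]

\begin{definition}
The pair $(\qg,\rg)$ is \emph{admissible} if $\fg(\qg,\rg)$ is transitive and
contains $\qg$, and if
\begin{equation}\label{eq_spec}
 \rho(\ad X|_\qg)\leq\dim\qg\cdot\rho(\ad X|_{\qg/\rg})
 \qquad\text{for all }X\in\qg .
\end{equation}
\end{definition}

\begin{lemma}\label{lem_adm}
The pair $(\qg_\infty,\rg_\infty)$ is admissible. Moreover, admissible pairs form
a closed subset of the product of Grassmannians of $\ig$.
\end{lemma}

\begin{proof}
Automorphisms of the semisimple algebra $\qg_i/\rg_i$ have determinant $\pm1$. So
Lemma \ref{lem_hat} gives
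$\qg_\infty\subset\hgo\subset\fg(\qg_\infty,\rg_\infty)$.

By continuity it suffices to check \eqref{eq_spec} for $(\qg_i,\rg_i)$. The
nilpotent ideal $\rg_i$ acts trivially on the composition factors of the
$\qg_i$-module $\qg_i\otimes\CC$. These are thus irreducible representations of
$\qg_i/\rg_i$, of dimension at most $\dim\qg_i$. In such a representation the
weights sum to zero, and any two of them differ by a sum of fewer than
$\dim\qg_i$ roots. Evaluating on the semisimple part of $X+\rg_i$ gives
\eqref{eq_spec}.

For the second claim, only transitivity is not obviously a closed condition. Let
$(\qg_j,\rg_j)\to(\qg,\rg)$ and $x\in S$. Choose $\psi_j\in\F(\qg_j,\rg_j)$ with
$\psi_j(o)=x$. These subconverge to an element of $\F(\qg,\rg)$ mapping $o$ to
$x$.
\end{proof}

\section{Admissible pairs on solvsolitons}\label{sec_sol}

In this section $(S,g)$ is a \emph{solvsoliton}: a simply-connected solvable Lie
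group with a left-invariant metric such that $\Ric=c\Id+D$, where $c<0$ and $D$
is a derivation of its Lie algebra $\sg$. Flat $\RR^n$ is included, with any
$c<0$. Every homogeneous expanding Ricci soliton is isometric to a solvsoliton,
by \cite[Cor.~B]{BL23} and \cite[Thm.~1.1]{Jab}. Since $S$ is diffeomorphic to
$\RR^n$, its isotropy groups are maximal compact. So every compact connected
subgroup of $\I$ has a fixed point.

Let $o$ be the identity and $\varphi_s$ the automorphism of $S$ with differential
$e^{sD}$. The Ricci flow with $g(1)=g$ is
\begin{equation}\label{eq_flow}
 g(t)=\tau\,\varphi_s^*g,\qquad \tau=1-2c(t-1),\qquad s=\frac{\log\tau}{2c}.
\end{equation}
It preserves isometries, so $(\varphi_s)_*$ acts on $\ig$ as $e^{s\hat D}$ for a
derivation $\hat D$. Write $\ig=\ig^o\oplus\sg$. Then $\hat D=D$ on $\sg$. Also
$\hat D=0$ on $\ig^o$, since the isotropy representation commutes with $\Ric$. In
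particular, $\hat D$ is diagonalizable over $\RR$.

\begin{theorem}[{\cite[Thm.~4.6]{LL}}]\label{thm_LL}
Let $\fg$ be the Lie algebra of a closed transitive subgroup of $\I$, with
$\hat D\fg\subset\fg$. Let $\ngo$ be its nilradical, and $\mg$ the orthogonal
complement of $\fg^o$ for the Killing form. Give $\fg$ a scalar product with
$\fg^o\perp\mg$ which equals $g$ on $\mg\simeq T_oS$, and define $H\in\fg$ by
$\langle H,X\rangle=\tr\ad X$. Then the symmetric part of $\hat D+\ad H$ on $\fg$
is positive semi-definite with image $\ngo$.
\end{theorem}

To match this with the formulation in \cite{LL}, note that $\hat D$ and $\ad H$
vanish on $\fg^o$ and preserve $\mg$, and that $\hat D|_\mg=\Ric-c\Id$. It is
shown there that the symmetric part in question vanishes on $\ngo^\perp$, and
equals the nilsoliton derivation on $\ngo$. The latter is positive definite
\cite{Heb}, \cite{Lau}.

\begin{lemma}\label{lem_trace}
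Let $(\qg,\rg)$ be an admissible pair of $\hat D$-invariant subspaces. If
$\qg/\rg$ is not semisimple, then $\tr(\hat D|_{\qg/\rg})>0$.
\end{lemma}

\begin{proof}
The algebra $\fg:=\fg(\qg,\rg)$ is $\hat D$-invariant, because
$\ad(\hat DX)=[\hat D,\ad X]$ and commutators are traceless. So Theorem
\ref{thm_LL} applies. Let $\beta$ be the symmetric part of $\hat D+\ad H$, and
let $\{e_a\}$ be an orthonormal basis of $\qg\cap\rg^\perp$. Since $H\in\fg$, the
map $\ad H$ is traceless on $\qg/\rg$. Thus
\[
 \tr(\hat D|_{\qg/\rg})=\sum_a\langle\beta e_a,e_a\rangle\geq0 ,
\]
and equality forces $\qg\cap\rg^\perp\perp\ngo$.

Let $\jg\subset\qg$ be the preimage of the nilradical of $\qg/\rg$. It is an
ideal of $\fg$, since derivations preserve the nilradical. For $X\in\jg$ the map
$\ad X$ is nilpotent on $\qg/\rg$. By \eqref{eq_spec} it is nilpotent on $\qg$,
and hence on $\fg$. Engel's theorem gives $\jg\subset\ngo$. If $\qg/\rg$ is not
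semisimple, then $\jg\cap\rg^\perp\neq0$, so equality is impossible.
\end{proof}

For each $t$, the norm \eqref{eq_norm} of the metric $g(t)/t$ induces a scalar
product on $\qg/\rg$. We denote by $v_\infty(t)$ the volume of a fixed basis of
$\qg/\rg$.

\begin{proposition}[Volume decay]\label{prop_decay}
Let $(\qg,\rg)$ be admissible, with $\qg/\rg$ not semisimple. Then
$v_\infty(t)\to0$ as $t\to\infty$. If $c=-\frac12$, then also
$v_\infty(t)\to\infty$ as $t\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq_flow}, the squared norm of $X\in\ig$ for the metric $g(t)/t$ is
\[
 \tfrac{\tau}{t}\,|(e^{s\hat D}X)_o|^2+|(\nabla e^{s\hat D}X)_o|^2 ,
\]
where lengths and $\nabla$ refer to $g$. In both cases of the statement,
$\tau/t$ stays between two positive constants. So up to a bounded factor
$v_\infty(t)$ equals
\[
 W(s):=\Vert e^{s\hat D}\omega_\qg\Vert\,/\,\Vert e^{s\hat D}\omega_\rg\Vert ,
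\]
where $\omega_\qg,\omega_\rg\in\Lambda^*\ig$ span the top exterior powers of
$\qg$ and $\rg$.

Decompose $\omega_\qg$ and $\omega_\rg$ into eigenvectors of $\hat D$. As
$s\to\pm\infty$ the extreme components dominate. Hence
$(e^{s\hat D}\qg,e^{s\hat D}\rg)$ converges to a $\hat D$-invariant pair
$(\qg^\pm,\rg^\pm)$, and $W(s)e^{-s\lambda^\pm}$ has a positive limit, where
$\lambda^\pm:=\tr(\hat D|_{\qg^\pm/\rg^\pm})$. Since $\varphi_s$ normalizes the
identity component of $\I$, the pairs $(e^{s\hat D}\qg,e^{s\hat D}\rg)$ are
admissible. By Lemma \ref{lem_adm}, so are their limits. The algebra
$\qg^\pm/\rg^\pm$ is a limit of algebras isomorphic to $\qg/\rg$, so its Killing
form is degenerate. Lemma \ref{lem_trace} gives $\lambda^\pm>0$. Finally,
$s\to-\infty$ as $t\to\infty$, and for $c=-\frac12$ we have $s\to+\infty$ as
$t\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

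We first show that if the Levi factor survives, then no topology is lost in the
limit.

\begin{proposition}\label{prop_top}
In the setting of Section \ref{sec_lim}, suppose that $\G_i$ is closed in the
isometry group of $M_i$, that $S$ is a solvsoliton, and that
$\qg_\infty/\rg_\infty$ is semisimple. Then $M_i$ is diffeomorphic to $\RR^n$ for
large $i$.
\end{proposition}

\begin{proof}
Take $i$ so large that $\qg_i/\rg_i\simeq\qg_\infty/\rg_\infty$, using Theorem
\ref{thm_stab}, and that $\dim[\hg_\infty,\hg_\infty]\leq\dim[\hg_i,\hg_i]$,
using semicontinuity of the rank. The isotropy group $\Hh_i$ is compact. Let
$\K_i\supset\Hh_i$ be a maximal compact subgroup of $\G_i$, with Lie algebra
$\kg_i$. Then $\K_i$ is connected, and $M_i$ is diffeomorphic to
$\K_i/\Hh_i\times\RR^m$ for some $m$.

The compact semisimple algebra $[\kg_i,\kg_i]$ embeds into $\qg_i/\rg_i$. By
Levi's theorem it is therefore isomorphic to a subalgebra
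$\kg\subset\qg_\infty$. The corresponding connected subgroup of $\I$ is compact,
so it fixes a point. The connected group with Lie algebra $\hgo$ is transitive
and normalizes $\ggo_\infty$. After conjugating by one of its elements, we have
$\kg\subset\ggo_\infty^o$. Lemma \ref{lem_iso} yields
$\kg\subset[\hg_\infty,\hg_\infty]$, hence
\[
 \dim[\kg_i,\kg_i]\leq\dim[\hg_\infty,\hg_\infty]\leq\dim[\hg_i,\hg_i].
\]
So $[\kg_i,\kg_i]=[\hg_i,\hg_i]\subset\hg_i$, and $\K_i/\Hh_i$ is a torus. Since
$M_i$ is simply-connected, this torus is a point.
\end{proof}

Let now $(M^n,g(t))$ be a simply-connected immortal homogeneous Ricci flow, with
a fixed base point. Let $\G$ be a connected transitive group of isometries of
$g(0)$. It preserves all $g(t)$. We need the following two results.

\begin{theorem}[\cite{Boh}, {\cite[Thm.~1]{BL18}}]\label{thm_blow}
There is a constant $C$ with $|\Rm(g(t))|\leq C/t$. For any sequence
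$t_i\to\infty$, a subsequence of $(M,g(t_i)/t_i)$ converges locally to a
homogeneous expanding Ricci soliton, which may be flat.
\end{theorem}

The derivative bounds required in Section \ref{sec_lim} follow from Shi's
estimates. As recalled in Section \ref{sec_sol}, the limit $S$ is a solvsoliton.
By Hamilton's compactness argument, the flows $g(t_it)/t_i$, pulled back to $B$,
subconverge smoothly on compact subsets of $B\times(0,\infty)$. The limit flow is
$\hgo$-invariant by Lemma \ref{lem_hat}. On $\hgo$-invariant metrics the Ricci
flow is an ordinary differential equation. So the limit flow is \eqref{eq_flow}.

Let $\qg:=[\ggo,\ggo]$, let $\rg$ be its radical, and fix a basis of $\qg/\rg$.
Denote by $v(t)$ the volume of this basis for the scalar product induced by the
norm \eqref{eq_norm} of $g(t)/t$. (If $\qg=\rg$, then $v\equiv1$.) Let $v_\infty$
be the function of Section \ref{sec_sol} for the pair $(\qg_\infty,\rg_\infty)$.
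Smooth convergence gives
\begin{equation}\label{eq_ratio}
 \frac{v(t_it)}{v(t_i)}\longrightarrow\frac{v_\infty(t)}{v_\infty(1)}
 \qquad\text{for all }t>0 .
\end{equation}

\begin{lemma}\label{lem_v}
We have $\inf_{t\geq1}v(t)>0$. Moreover, $\qg_\infty/\rg_\infty$ is semisimple if
and only if $v(t_i)$ is bounded.
\end{lemma}

\begin{proof}
In an orthonormal basis for time $t$, the Killing form of $\qg/\rg$ has
determinant $\kappa/v(t)^2$ for a constant $\kappa\neq0$. This determinant is
bounded, by \eqref{eq_bracket} and Theorem \ref{thm_blow}. Along $t_i$ it
converges to the determinant of the Killing form of $\qg_\infty/\rg_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
One implication is due to \cite{BB} and \cite{Laf}. For the other, lift the
immortal flow to the universal cover $M$, and let $\G$ be the identity component
of the isometry group. By Lemma \ref{lem_v} we can choose $t_i\geq i$ with
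$v(t_i)\leq2\inf_{t\geq i}v(t)$. Then \eqref{eq_ratio} gives
$v_\infty(t)\geq\frac12v_\infty(1)$ for all $t\geq1$. The pair
$(\qg_\infty,\rg_\infty)$ is admissible by Lemma \ref{lem_adm}. So
$\qg_\infty/\rg_\infty$ is semisimple by Proposition \ref{prop_decay}, and $M$ is
diffeomorphic to $\RR^n$ by Proposition \ref{prop_top}.
\end{proof}

\section{Proof of Theorem \ref{thm_pinch}}\label{sec_pinch}

We begin with a Bochner-type estimate for central elements.

\begin{lemma}\label{lem_cliff}
Let $\G$ be a transitive Lie group of isometries of $(M^n,g)$, where
$\ric_g\leq-\frac12g$ and $|\Rm|\leq\Lambda$. Then every central element
$z\neq e$ of $\G$ satisfies $d(o,zo)\geq\delta_0(n,\Lambda)>0$.
\end{lemma}

\begin{proof}
By transitivity $zo\neq o$. Let $\gamma:[0,\delta]\to M$ be a minimal unit speed
geodesic from $o$ to $zo$. Each $X\in\ggo$ is $z$-invariant, and $g(X,\gamma')$
is constant. Hence $z_*\gamma'(0)=\gamma'(\delta)$. So for the Jacobi field
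$J=X\circ\gamma$, the function $g(J',J)$ has the same value at both ends.
Therefore
\[
 0\leq\int_0^\delta|J'|^2=\int_0^\delta g(R(J,\gamma')\gamma',J)
 \leq C\delta\max|J|^2 .
\]
If $|J(0)|=1$ and $\delta$ is small, it follows that $J$ differs from a parallel
unit field by $O(\delta)$. Sum over $n$ such fields which are orthonormal at $o$.
This gives $0\leq\delta\,(-\frac12+O(\delta))$, with constants depending only on
$n$ and $\Lambda$.
\end{proof}

Suppose that Theorem \ref{thm_pinch} fails in dimension $n$. Then there are
counterexamples $(\bar M_i,g_i)$ with $\Ric_{g_i}+\Id\to0$. Let $M_i$ be the
universal cover, and let $\G_i$ be the identity component of the centralizer of
the deck group in the isometry group of $M_i$. This is a closed transitive
subgroup. We will show, for large $i$ in a subsequence, that
\begin{enumerate}
\item[(a)] $M_i$ is diffeomorphic to $\RR^n$;
\item[(b)] $\ggo_i$ contains a transitive solvable subalgebra;
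\item[(c)] $\bar M_i$ is simply-connected.
\end{enumerate}
This is a contradiction. Indeed, the derived algebra of a transitive solvable
algebra meets the isotropy trivially. Any complement of the isotropy containing
it is a subalgebra, and the corresponding group acts simply transitively on a
simply-connected manifold.

\subsection*{Proof of (a)}
Every homogeneous $n$-manifold satisfies $|\Rm|\leq C(n)|\Ric|$, by the gap
theorem of \cite{BLS}. So the Ricci flows starting at $g_i$ exist on a common
interval $[0,t_0]$, with uniformly bounded curvature. The traceless Ricci tensor
$E$ satisfies $(\partial_t-\Delta)|E|^2\leq C|\Rm||E|^2$, and $|E|^2$ is constant
in space. Hence $E\to0$ at time $t_0$. If $t_0$ is small, then
$\scal\leq-n/2$ at that time. Claims (a)--(c) do not involve the metric, so we
may replace $g_i$ by $g_i(t_0)$, rescaled to have $\scal=-n$. Then all
derivatives of the curvature are bounded, and still $\Ric_{g_i}+\Id\to0$.

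The limit metric on $B$ is locally homogeneous with $\ric=-g$. A locally
homogeneous space with non-positive Ricci curvature is locally isometric to a
homogeneous one \cite{Spi}. So the $M_i$ converge locally to a homogeneous
Einstein space $S$, which is a solvmanifold by \cite{BL23}, \cite{BL22}. Thus
$S$ is a solvsoliton with $\hat D=0$. By Lemmas \ref{lem_adm} and
\ref{lem_trace}, $\qg_\infty/\rg_\infty$ is semisimple. Proposition
\ref{prop_top} gives (a).

\subsection*{Proof of (b)}
Let $\lgo\subset\qg_\infty$ be a subalgebra complementary to $\rg_\infty$, and
let $\lgo=\kg\oplus\bg$ be an Iwasawa decomposition, with $\bg$ solvable. Let
$\Ll$ be the connected subgroup with Lie algebra $\lgo$ in the simply-connected
complex group of $\lgo\otimes\CC$. All finite-dimensional representations of
$\lgo$ integrate to $\Ll$, and $\kg$ generates a compact subgroup of $\Ll$. Let
$Z_1,\dots,Z_k$ be a basis of the centre of $\kg$ with $\exp Z_j=e$ in $\Ll$. Now
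let $\iota$ be any homomorphism from $\lgo$ to the Lie algebra of a connected Lie
group. Then the elements $\exp\iota(Z_j)$ are central. If they are all trivial,
then $\iota(\kg)$ generates a compact subgroup.

The centre of the identity component of $\I$ is discrete by Lemma
\ref{lem_cliff}. The quotient of $S$ by it is a homogeneous Einstein space, so it
is diffeomorphic to $\RR^n$ by \cite[Thm.~A]{BL23}. Hence this centre is trivial,
and $\kg$ generates a compact subgroup of $\I$. After conjugating $\lgo$ as in
the proof of Proposition \ref{prop_top}, we may assume $\kg\cdot o=0$.

Theorem \ref{thm_stab} gives homomorphisms $\iota_i:\lgo\to\qg_i$ converging to
the inclusion. By dimension, $\iota_i(\lgo)$ is a Levi subalgebra of $\ggo_i$.
The central element $\exp\iota_i(Z_j)$ moves $o_i$ by at most
$|\iota_i(Z_j)_{o_i}|$, which tends to zero. By Lemma \ref{lem_cliff} it is
trivial for large $i$. So $\iota_i(\kg)$ generates a compact subgroup of $\G_i$,
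and by (a) this subgroup fixes a point. Hence the solvable algebra
$\iota_i(\bg)+\operatorname{rad}\ggo_i$ is transitive.

\subsection*{Proof of (c)}
By (b) there is a connected, solvable, transitive group $\bar\G_i$ of isometries
of $\bar M_i$, which we may take to be closed. Replace $\G_i$ by the connected
lift of $\bar\G_i$ to $M_i$, and apply Section \ref{sec_lim} to these groups. Now
$\qg_i=[\ggo_i,\ggo_i]$ is a nilpotent ideal of $\ggo_i$, and $\qg_\infty$ is a
nilpotent ideal of $\hgo$. Both meet the isotropy trivially.

Suppose that $\bar M_i$ is not simply-connected. Then the isotropy group is
properly contained in a maximal compact subgroup of $\bar\G_i$, which is a torus.
Choose $Z_i\notin\hg_i$ in its Lie algebra. An element of $\qg_i$ tangent to this
torus is both $\ad$-nilpotent and $\ad$-semisimple. It is therefore central, and
so zero by Lemma \ref{lem_cliff}. Thus $Z_i\notin\qg_i+\hg_i$. We obtain
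$Y_i\in\RR Z_i+\qg_i$ whose value $w_i$ at $o_i$ is a unit vector orthogonal to
$\qg_i\cdot o_i$. By Lie's theorem, $\ad Y_i$ has purely imaginary spectrum. Let
$w:=\lim w_i$. Then $w\perp\qg_\infty\cdot o$.

Choose a full flag $(V_i^j)_j$ of $\ggo_i$-invariant subspaces of
$\qg_i\otimes\CC$. It converges to a $\hgo$-invariant flag $(V^j)_j$ of
$\qg_\infty\otimes\CC$. Regard a unit vector of $\Lambda^jV_i^j$ as a multivector
field, and let $b_i^j$ be the logarithm of its length. Then
\[
 X(b_i^j)=\operatorname{Re}\tr(\ad X|_{V_i^j})\qquad\text{for }X\in\ggo_i ,
\]
so $db_i^j(w_i)=0$. Since $\qg_\infty^o=0$, the $b_i^j$ converge smoothly near
$o$ to the analogous functions $b^j$, and the same formula holds for
$X\in\hgo$. As $db^j(w)=0$ for all $j$, we conclude:
\begin{equation}\label{eq_imag}
 \text{if $Y\in\hgo$ and $Y_o=w$, then $\ad Y|_{\qg_\infty}$ has imaginary
 spectrum.}
\end{equation}

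Next, every vector orthogonal to $\qg_i\cdot o_i$ defines a linear form on
$\ggo_i$ which vanishes on $\qg_i+\hg_i$. It thus defines a closed
$\G_i$-invariant $1$-form $\alpha$. By Bochner's formula,
$|\nabla\alpha|^2=-\ric(\alpha^\sharp,\alpha^\sharp)$. So orthonormal bases of
these forms converge uniformly on $B$ to closed $\hgo$-invariant forms. The
common kernel of the limit forms at $o$ contains $\qg_\infty\cdot o$, and equals
it by dimension. Closed invariant forms vanish on brackets. Hence
$[\hgo,\hgo]\subset\qg_\infty+\hgo^o$.

The isotropy algebra $\hgo^o$ acts trivially on $(\qg_\infty\cdot o)^\perp$, and
it preserves a full complex flag of $\qg_\infty\cdot o$. So $[\hgo^o,\hgo^o]$
acts nilpotently on $T_oS$ and is zero. It follows that $\hgo$ is solvable. Then
$[\hgo,\hgo]+\qg_\infty$ lies in the nilradical of $\hgo$ and meets $\hgo^o$
trivially. Thus $[\hgo,\hgo]\subset\qg_\infty$.

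Any complement $\sg\supset\qg_\infty$ of $\hgo^o$ in $\hgo$ is now a solvable
subalgebra acting simply transitively on $S$. Let $Y\in\sg$ satisfy $Y_o=w$. Then
$Y\perp[\sg,\sg]$, and $\ad Y$ has imaginary spectrum on $\sg$ by
\eqref{eq_imag}. Einstein solvmanifolds are standard \cite{Lau}. In a standard
Einstein solvmanifold, for $Y\perp[\sg,\sg]$ the map $\ad Y$ is normal
\cite[Thm.~4.10]{Heb}, and $-\ric(Y,Y)$ is the squared norm of its symmetric
part. Our $\ad Y$ is therefore skew-symmetric, and $\ric(w,w)=0$. This
contradicts $\ric=-g$. So (c) holds, and Theorem \ref{thm_pinch} is proved.
\qed

\section{Proof of Theorem \ref{thm_ss}}\label{sec_ss}

We use the notation of Section \ref{sec_main} for the semisimple group $\G$, so
that $\qg=\ggo$ and $\rg=0$. By Theorem \ref{thm_main}, $M$ is diffeomorphic to
$\RR^n$. By \cite[Cor.~2]{BL18} the blow-downs are then non-collapsed, and they
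subconverge in the pointed Cheeger--Gromov topology to a soliton on $\RR^n$. It
suffices to identify the limit $S$ along an arbitrary sequence $t_i\to\infty$.

\begin{lemma}\label{lem_bdd}
The function $v$ is bounded on $[1,\infty)$. For every limit,
$\ggo_\infty\simeq\ggo$ and we may take $c=-\frac12$.
\end{lemma}

\begin{proof}
If $S$ is flat, we choose $c=-\frac12$. Otherwise $c\geq-\frac12$, since the flow
\eqref{eq_flow} exists on $(0,\infty)$. If $c>-\frac12$, it extends smoothly to
$t=0$. The non-zero ideal $\ggo_\infty$ of the transitive algebra $\hgo$ has
$\ggo_\infty\cdot o\neq0$. So in this case $v_\infty(t)\to\infty$ as $t\to0$.

If $v$ were unbounded, we could choose $t_i\to\infty$ with
$v(t_i)=\max_{[1,t_i]}v\to\infty$. Then $v_\infty\leq v_\infty(1)$ on $(0,1]$ by
\eqref{eq_ratio}, so $c=-\frac12$. But $\ggo_\infty$ is not semisimple by Lemma
\ref{lem_v}, which contradicts Proposition \ref{prop_decay}.

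Thus $v$ is bounded above and below. For every limit, $v_\infty$ is then bounded,
so $c=-\frac12$. Also $\ggo_\infty$ is semisimple by Lemma \ref{lem_v}, and
isomorphic to $\ggo$ by Theorem \ref{thm_stab}.
\end{proof}

Since $\ggo_\infty$ is a semisimple ideal, we have $\hgo=\ggo_\infty\oplus\cg$,
where $\cg$ is its centralizer in $\hgo$. Let $\ngo$ be the nilradical of $\ig$.

\begin{lemma}
The ideal $\cg$ is central in $\hgo$ and is contained in $\ngo$.
\end{lemma}

\begin{proof}
As there is no collapse, $B$ embeds into $M$, and lifts are just restrictions.
Let $C\in\cg$ be small and write $\exp C=\lim\psi_i$ with $\psi_i\in\G$. Let
$\iota_i:\ggo_\infty\to\ggo$ be the isomorphisms given by Theorem \ref{thm_stab}.
The automorphisms $\iota_i^{-1}\Ad(\psi_i)\iota_i$ of $\ggo_\infty$ tend to the
identity. Hence $\Ad\psi_i=\Ad\exp\iota_i(X_i)$ with $X_i\to0$. So $\exp C$ is
the limit of the central elements $\psi_i\exp(-\iota_i(X_i))$ of $\G$. By Lemma
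\ref{lem_hat}, $C$ is central in $\hgo$.

Since $\hgo$ is transitive, the $\Ad(\I)$-orbit of $C$ equals its orbit under the
compact isotropy group. The elements of $\ig$ with bounded orbit form an ideal
$\bg$ which has an invariant scalar product. Then $[\bg,\bg]$ is a compact
semisimple ideal. It vanishes at one point, hence at all points. So $\bg$ is an
abelian ideal, and $\cg\subset\bg\subset\ngo$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ss}]
The character $\tr\ad$ of $\ig$ vanishes on $\ggo_\infty$, on $\ngo$ and on
$\ig^o$, and these span $\ig$. So Theorem \ref{thm_LL} applies to $\fg=\ig$ with
$H=0$. It shows that the subalgebra $\ug:=\ker\hat D$ is complementary to $\ngo$,
that $\ug\cdot o\perp\ngo\cdot o$, and that $\Ric=-\frac12\Id$ on $\ug\cdot o$.
By the Levi--Malcev theorem, $\ggo_\infty$ is conjugate in $\I$ to a subalgebra
of $\ug$. Therefore
\[
 \ggo_\infty\cdot x\perp\cg\cdot x,\qquad
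 \Ric=-\tfrac12\Id\ \text{ on }\ \ggo_\infty\cdot x
\]
at some point $x$, and by $\hgo$-invariance at every point.

These two distributions are complementary and tangent to orbits of isometric
actions. So both are totally geodesic, and $S=X\times\RR^k$ by de Rham's theorem.
Here $X$ is Einstein with constant $-\frac12$, and $\ggo_\infty$ acts effectively
and transitively on it. The closure of the corresponding group of isometries of
$X$ is unimodular, because it has a dense perfect subgroup. By
\cite[Thm.~A]{BLuni}, a connected unimodular group acting properly and
transitively on a negative Einstein manifold is semisimple, and the manifold is
its symmetric space. The closure has the same derived algebra as the group
itself, so its Lie algebra is $\ggo_\infty\simeq\ggo$. Thus $S$ is the space in
the statement, for every sequence $t_i$.
\end{proof}

\appendix

\section{Almost Einstein metrics on $S^3\times\RR^{n-3}$}\label{app}

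The following examples use Will's idea \cite{Wil} of degenerating
$\mathfrak u(2)\ltimes V$ to a solvable Lie algebra.

\begin{proposition}\label{prop_ex}
Let $m\geq1$ and $n=2(m+1)^2+4$. There is a Lie group diffeomorphic to
$S^3\times\RR^{n-3}$ with a left-invariant metric for which all eigenvalues of
$\Ric+\Id$ lie in $(-2/m,2/m)$.
\end{proposition}

\begin{proof}
Let $\mathsf{SU}(2)$ act irreducibly on $\CC^{m+1}$, and on
$V:=\End(\CC^{m+1})$ by left multiplication. Form
$(\mathsf{SU}(2)\times\RR)\ltimes V$, where a generator $X_0$ of the second
factor acts as $(\dim_\RR V)^{-1/2}\Id$. Under conjugation,
$V=V_0\oplus\dots\oplus V_m$ with $V_l$ irreducible of complex dimension $2l+1$.
By the Clebsch--Gordan rule, left multiplication by $\mathfrak{su}(2)$ maps $V_l$
into $V_{l-1}\oplus V_l\oplus V_{l+1}$. For $l<m$ the component
$V_l\to V_{l+1}$ is non-zero, since $\mathfrak{su}(2)$ generates the algebra $V$.

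Let $X_1,X_2,X_3$ be a standard basis of $\mathfrak{su}(2)$. Declare
$X_0,\eta X_1,\eta X_2,\eta X_3$ to be orthonormal and orthogonal to $V$. On $V$
take the standard norm, multiplied by $c_l\eta^{-l}$ on $V_l$. As $\eta\to0$, the
structure constants converge to those of $\RR^4\ltimes V$. There $X_0$ acts as
before, and the other three basis vectors act by commuting maps $A_j$ with
$A_jV_l\subset V_{l+1}$. Choose the $c_l$ so that
$a_l:=\sum_j\Vert A_j|_{V_l}\Vert^2=6/m$ for $0\leq l<m$, and set
$a_{-1}=a_m=0$.

In the limit $\ric(\RR^4,V)=0$. For $Y\in\RR^4$, the number $-\ric(Y,Y)$ is the
squared norm of the symmetric part of $\ad Y$. By equivariance under conjugation
we have $\tr(A_jA_k^t)=2\delta_{jk}$, so $\Ric=-\Id$ on $\RR^4$. On $V$ we have
$\Ric+\Id=\frac12\sum_j[A_j,A_j^t]$. By Schur's lemma this acts on $V_l$ as the
scalar $(a_{l-1}-a_l)/(2\dim_\RR V_l)$, whose modulus is at most $3/(2m)$. The
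Ricci curvature is continuous in the structure constants, so the claim holds for
small $\eta$.
\end{proof}

Products with real hyperbolic spaces give non-contractible examples in all large
dimensions. Hence $\varepsilon(n)=O(n^{-1/2})$ in Theorem \ref{thm_pinch}. By
Theorem \ref{thm_main}, the Ricci flows of all these almost Einstein metrics have
finite extinction time.

\end{document}
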